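\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vr}{\operatorname{vr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Law}{\operatorname{Law}}

\begin{document}

\title{Hessian metrics, Calabi's tensor, and the volume ratio of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the volume ratio of any two convex bodies in $\R^n$ is at most $C\sqrt n\,(\log\log n)^{50}$. The best published bound is $C\sqrt{n\log n}$, and the factor $\sqrt n$ is necessary. The proof rests on a structure theorem: in a suitable position, the polar of a symmetric convex body lies, up to a small error, in the convex hull of essentially $n$ vectors. To find these vectors we equip the body with the Hessian metric of a Monge--Amp\`ere equation and split the tensor of third derivatives into independent blocks of small rank. Each block is controlled by the sign of the Bakry--\'Emery tensor.
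\end{abstract}

\maketitle

\section{Introduction}

How well can one convex body be filled by an affine copy of another? For convex bodies $K,L\subset\R^n$ this is measured by the volume ratio
$$
\vr(K,L)=\inf\Bigl\{\bigl(|K|/|TL|\bigr)^{1/n}:\ T \text{ is affine},\ TL\subset K\Bigr\}.
$$
The problem is to determine the order of its largest value.

The cube and the ball show that this value is at least $c\sqrt n$. In fact, for every $K$ there is an $L$ with $\vr(K,L)\ge c\sqrt n$ (see \cite{GMP1}). Giannopoulos and Hartzoulaki \cite{GH} proved in 2002 that $\vr(K,L)\le C\sqrt n\log n$. After the optimal mean width estimates of Bizeul \cite{Biz} and of Paouris and Pathak \cite{PP}, the bound was lowered to $C\sqrt{n\log n}$ by Galicer, Merzbacher and Pinasco \cite{GMP2}. Whether $C\sqrt n$ is possible is Problem 39 in the survey \cite{LS}. We show that no power of $\log n$ is needed.

\begin{theorem}\label{main}
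For $n\ge16$ and all convex bodies $K,L\subset\R^n$
$$
\vr(K,L)\le C\sqrt n\,(\log\log n)^{50}.
$$
\end{theorem}

This determines the largest volume ratio up to a power of $\log\log n$. We have not removed this last factor, so the bound $C\sqrt n$ itself remains open. The exponent is not optimized.

Let us explain where the logarithm comes from. A Gaussian matrix has entries of size $\sqrt{\log n}$, so a typical random operator loses this factor already for the cube and the cross-polytope. In that example one can condition on all $n^2$ entries being small. For general bodies there are no entries to condition on, and our main task is to produce them.

Call an at most countable set $Z$ of nonzero vectors in the Euclidean unit ball $\BB$ {\it admissible} if $\sum_{z\in Z}e^{-1/|z|^2}\le n$. Then
\begin{equation}\label{adm}
\sum_{z\in Z}e^{-u/|z|^2}\le ne^{1-u},\qquad u\ge1 .
\end{equation}
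Let $[Z]$ be the closed convex hull of $Z\cup-Z$. We write $\gamma$ for the standard Gaussian measure, $g$ for a vector with law $\gamma$, and $w(S)=\E\sup_{y\in S}\langle g,y\rangle$.

\begin{theorem}\label{structure}
If $n$ is large enough, every origin-symmetric convex body in $\R^n$ has an invertible linear image $A$ such that
\begin{enumerate}
\item[(a)] $\frac12\BB\subset A$, \ $|A|^{1/n}\le C$, \ $|A^\circ|^{1/n}\ge c/n$;
\item[(b)] $w(A^\circ)\le C\sqrt{\log n}$, and $-\log\gamma(tA)\le Ce^{-ct^2}n\log n$ for $t\ge8$;
\item[(c)] $A^\circ\subset 2(\log\log n)^{24}\,[Z]+\frac{4}{\log n}\BB$ for some admissible $Z$.
\end{enumerate}
\end{theorem}

The new part is (c). Estimates of type (b) go back to \cite{Biz}, \cite{PP}; we derive them again because our position is different.

Our method comes from the work of Kolesnikov \cite{Kol}. Following Calabi \cite{Cal}, he attaches to a solution of a Monge--Amp\`ere equation the Riemannian metric $D^2\Phi$. He shows that the Bakry--\'Emery tensor of the resulting metric-measure space is $\frac14\Phi_{iab}\Phi_j^{ab}$ plus explicit terms, and extracts dimension-free estimates from it. For the equation $\det D^2\Phi=e^\Phi$ this tensor is non-positive \cite{KK}, which bounds Calabi's tensor $\Phi_{iab}\Phi_j^{ab}$ by twice the metric. We use this bound as the variance hypothesis of the non-commutative Khintchine inequality.

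Here is an outline. For a suitable dual potential $\Psi$ and $y\in A^\circ$ one has, after averaging,
$$
y\approx-\int_0^\infty D^3\Psi(ay)(y,y)\,da ,
$$
and the energy of the ray $a\mapsto ay$ in the Hessian metric is bounded. We hide $ay$ in a noisy sum of many similar vectors. Along this sum the smoothed tensor $D^3\Psi$ is almost additive. We then resample the summands given the noisy sum. This rewrites $y$ in terms of independent blocks which together carry little information about $y$. Hence one short list of blocks serves most $y$ at once. Resampling of this kind is used in the Bayesian proof of the spread lemma \cite{MNSZ}.

The same proof estimates the volume of the unit ball of any space of operators, that is, of an injective tensor product.

\begin{theorem}\label{tensor}
For $n\ge16$ and origin-symmetric convex bodies $A_1,A_2\subset\R^n$
$$
\bigl|\{T\in\R^{n\times n}:TA_1^\circ\subset A_2\}\bigr|^{1/n^2}\ge \frac{c\,|A_1|^{1/n}|A_2|^{1/n}}{(\log\log n)^{50}} .
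$$
\end{theorem}

Throughout, $c,C>0$ are universal constants, $\|\cdot\|$ is the Hilbert--Schmidt norm, and $\ell=\log\log n$. We assume that $n$ is large, since for bounded $n$ Theorems \ref{main} and \ref{tensor} follow from John's theorem. The classical inequalities of convex geometry that we quote by name can be found in \cite{AGM}.

\section{The Hessian metric and the balanced position}

Let $A$ be an origin-symmetric convex body. For a symmetric $3$-tensor $T$ we denote by $T[v]$ the matrix $T(v,\cdot,\cdot)$ and by $T(u,v)$ the vector $T(u,v,\cdot)$.

\begin{theorem}[\cite{CY}, \cite{KK}]
There is a unique smooth convex solution of $\det D^2\Phi=e^{\Phi}$ in the interior of $A$ which tends to $+\infty$ at $\partial A$. The Bakry--\'Emery tensor of the space $(D^2\Phi,e^\Phi dx)$ is non-positive.
\end{theorem}

By the formula of \cite[Section 4]{Kol} this tensor equals $\frac14\Phi_{iab}\Phi_j^{ab}-\frac12\Phi_{ij}$. Thus the theorem says that
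\begin{equation}\label{calabi}
\bigl\|(D^2\Phi)^{-1/2}D^3\Phi[v]\,(D^2\Phi)^{-1/2}\bigr\|^2\le2\,\Phi_{vv}.
\end{equation}
The trace of the matrix on the left is $\Phi_v$. Hence $\Phi_v^2\le2n\Phi_{vv}$, so $e^{-\Phi/2n}$ is concave. By uniqueness $\Phi$ is even. Consequently
\begin{equation}\label{half}
\Phi\ge\Phi(0),\qquad \Phi(z/2)\le\Phi(0)+2n\log2\quad(z\in A).
\end{equation}

Let $\nu$ be a finitely supported probability measure on $A^\circ$ and $\Sigma=\int y\otimes y\,d\nu$. Set
$$
U(x)=5\Phi(x)+\frac n2\langle\Sigma x,x\rangle,\qquad \psi=\Bigl(U+\frac12|x|^2\Bigr)^*,\qquad H=D^2\psi ,
$$
where the star is the Legendre transform. Then $\psi$ is smooth and even, $\nabla\psi\in A$, and $H=(I+G)^{-1}$ with $G=D^2U(\nabla\psi)$. Since $G\ge5D^2\Phi(\nabla\psi)$, inequality \eqref{calabi} gives
\begin{equation}\label{calabiU}
\|G^{-1/2}D^3U[v]\,G^{-1/2}\|^2\le\tfrac25\langle Gv,v\rangle .
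\end{equation}

We need a form of this bound that survives averaging. For a matrix $B\ge0$ write $T\prec B$ if
$$
2\sum_{k=1}^nT(e_k,v,v_k)\le\langle Bv,v\rangle+\sum_{k=1}^n\langle Bv_k,v_k\rangle\qquad\text{for all } v,v_1,\dots,v_n .
$$
Such pairs $(T,B)$ form a convex cone. The relation is preserved when $T$ changes sign, when $B$ increases, and when all arguments of $T$ and $B$ are composed with one orthogonal projection. It means that $T[e_k]=B^{1/2}T_kB^{1/2}$ for symmetric operators $T_k$ on the range of $B$ with $\sum T_k^2\le I$. In particular $|T(v,v)|\le\langle Bv,v\rangle$, and $\|T[v]\|\le|v|$ if $B\le I$. The non-commutative Khintchine inequality \cite{Tro} bounds the expected operator norm of $\sum g_kT_k$, and so
\begin{equation}\label{nck}
w\bigl(\{\pm T(u,u):\langle Bu,u\rangle\le1\}\bigr)\le\sqrt{2\log 2d}\qquad\text{if } T\prec B,\ \operatorname{rank}B\le d .
\end{equation}

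\begin{lemma}\label{basic}
One has $D^3\psi\prec H$. For all $z\in\R^n$ and $y\in A^\circ$
$$\int_\R\langle H(z+ay)y,y\rangle\,da\le2.$$
\end{lemma}
\begin{proof}
We have $D^3\psi[v]=-H\,D^3U[Hv]\,H$, $H\le G^{-1}$ and $H\le I$. So \eqref{calabiU} yields $\|D^3\psi[v]H^{-1/2}\|^2\le\langle Hv,v\rangle$, which implies the first claim. The integral is the increment of $\langle\nabla\psi,y\rangle\in[-1,1]$.
\end{proof}

We call the pair $(A,\nu)$ {\it balanced} if $\E H(g)=\frac12I$. Such pairs are constructed in Section \ref{hull}. The next proof is a reverse H\"older argument in the spirit of \cite[Section 6.2]{Kol} and \cite{CK}.

\begin{proposition}\label{volume}
If $(A,\nu)$ is balanced, then $\Sigma\le I/n$ and $A$ satisfies {\rm(a)}.
\end{proposition}
\begin{proof}
The first claim follows from $H\le(I+n\Sigma)^{-1}$. For $y\in A^\circ$, integration by parts gives $\frac12|y|^2=\E\langle\nabla\psi(g),y\rangle\langle g,y\rangle\le|y|$. Hence $A^\circ\subset2\BB$.

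Put $R=G^{-1}$. Then $\partial_kR=-R^{1/2}T_kR^{1/2}$, where $T_k=R^{1/2}D^3U[He_k]R^{1/2}$. The operator norm of $G^{1/2}H$ is at most $\frac12$. So \eqref{calabiU} and the symmetry of $D^3U$ give $\sum T_k^2\le\frac1{10}I$. In particular $\log\langle Rv,v\rangle$ is Lipschitz, and $R(g)$ has all moments. By the Gaussian Poincar\'e inequality
$$
\E\|R-\E R\|^2\le\sum_k\E\Tr(R^2T_k^2)\le\tfrac1{10}\E\|R\|^2 ,
$$
that is, $\E\|R-\E R\|^2\le\frac19\|\E R\|^2$. The matrix $J=I-H=(I+R)^{-1}$ has mean $\frac12I$. Therefore
$$
\tfrac12\|\E R\|\le\E\|RJ\|+\E\|(\E R-R)J\|\le\sqrt n+\tfrac13\|\E R\| ,
$$
and $\E\Tr R\le6n$.

The set $\{z:|z|^2\le4n,\ \Tr R(z)\le24n\}$ thus has Gaussian measure, and hence volume, at least $\frac12$. On it the injective map $z\mapsto p=z-\nabla\psi(z)$ has Jacobian $\det J\ge25^{-n}$. With $x=\nabla\psi(z)$ one has $p=\nabla U(x)$. By convexity and \eqref{half}, for $u\in A$
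$$
\langle p,u/2\rangle\le\langle p,x\rangle+U(u/2)-U(x)\le|z|^2/4+Cn .
$$
So the image lies in $CnA^\circ$, and $|A^\circ|^{1/n}\ge c/n$. The Blaschke--Santal\'o inequality gives $|A|^{1/n}\le C$.
\end{proof}

\section{A diffusion estimate}

In Sections 3--5 the pair $(A,\nu)$ is balanced. The following comparison of a martingale with Brownian motion is of the kind used in \cite{EL}.

\begin{proposition}\label{dist}
For $t\ge4$ one has $\E\dist(g,tA)^2\le ne^{-t^2/512}$.
\end{proposition}
\begin{proof}
Let $W_s$ be a Brownian motion. Set $X_s=\E[\nabla\psi(W_1)\mid W_s]\in A$ and $H_s=\E[H(W_1)\mid W_s]$. Then $X_0=0$, $H_0=\frac12I$, $dX_s=H_s\,dW_s$, and $dH_s=\sum_kT_{k,s}\,dW^k_s$. Here $\sum_kT_{k,s}^2\le I$ by Lemma \ref{basic}. The second derivative of $S\mapsto\Tr e^S$ in a symmetric direction $T$ is at most $\Tr(e^ST^2)$. So It\^o's formula gives $\E\Tr e^{\lambda(H_0-H_s)}\le ne^{\lambda^2s/2}$. Taking $\lambda=1/(4s)$, we see that the expected number of eigenvalues of $H_s$ below $\frac14$ is at most $ne^{-1/(32s)}$.

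Let $\sigma=16/t^2$ and $u(s,x)=\E\dist(x+\frac14W_{\sigma-s},A)^2$. Then $0\le D^2u\le2I$, and for $s<\sigma$
$$
\frac d{ds}\E u(s,X_s)=\frac12\E\Tr\Bigl[D^2u\,\Bigl(H_s^2-\frac1{16}I\Bigr)\Bigr]\ge-\frac n{16}e^{-1/(32\sigma)} .
$$
It remains to integrate, using $u(\sigma,X_\sigma)=0$ and $u(0,0)=t^{-2}\E\dist(g,tA)^2$.
\end{proof}

\begin{corollary}\label{corb}
The body $A$ satisfies {\rm(b)}.
\end{corollary}
\begin{proof}
Put $D=ne^{-t^2/512}$. Since $\frac12\BB\subset A$, we have $w(A^\circ)\le t+2\sqrt D$. Choosing $t$ so that $D=1$ gives the first claim. If $D\le1$, Markov's inequality yields $\gamma(2tA)\ge1-D/4$. If $D>1$, then $\gamma(tA+\sqrt{2D}\,\BB)\ge\frac12$. By the dual Sudakov inequality $\sqrt{2D}\,\BB$ is covered by $e^{CD\log n}$ translates of $A$. Anderson's inequality now gives $\gamma(2tA)\ge\frac12e^{-CD\log n}$.
\end{proof}

\section{A representation formula for points of the polar body}

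We first make the potential almost quadratic at typical Gaussian points. The device resembles Pisier's estimate of the $K$-convexity constant \cite{Pis}. Let $O_sf(z)=\E f(sz+\sqrt{1-s^2}\,g)$. This operator multiplies the Hermite component of degree $k$ by $s^k$. For $s\le\frac12$ and Hilbert-valued $f$, Bessel's inequality gives
\begin{equation}\label{smooth}
\|\nabla O_sf\|\le\sup\|f\| .
\end{equation}

\begin{lemma}\label{linear}
There are a smooth function $\Psi$ and a matrix field $0\le B\le I$ such that
\begin{enumerate}
\item $D^3\Psi\prec CB$ and $|D^2\Psi\,v|^2\le C\langle Bv,v\rangle$;
\item $\int_\R\langle B(z+ay)y,y\rangle\,da\le C\ell^{20}$ for $z\in\R^n$, $y\in A^\circ$;
\item $D^2\Psi$, $D^3\Psi$ and $B$ are $C$-Lipschitz with respect to $\|\cdot\|$;
\item $\E\bigl(\|D^2\Psi(g)-I\|^2+\|D^3\Psi(g)\|^2+\|I-B(g)\|^2\bigr)\le ne^{-\ell^{10}}$.
\end{enumerate}
\end{lemma}
\begin{proof}
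Let $N=\lceil\ell^{10}\rceil$. By the extremal property of Chebyshev polynomials, $|p(0)|\le C\max_{[N^{-2},1/2]}|p|$ whenever $\deg p\le N$. By duality there are finitely many $s_i\in[N^{-2},\frac12]$ and $c_i\in\R$ with $\sum|c_i|\le C$ and $\sum c_ip(s_i)=2p(0)$ for all such $p$. Set
$$
\Psi=\sum c_is_i^{-2}O_{s_i}\psi,\qquad B_0=\sum|c_i|\,O_{s_i}H,\qquad B=\min(B_0,I),
$$
the minimum being taken in the spectral sense. Then $B\le B_0\le CB$ and $D^2\Psi=\sum c_iO_{s_i}H$. So (1) and (2) follow from Lemma \ref{basic} and $H^2\le H$. Claim (3) follows from $\|D^3\psi[v]\|\le|v|$, from \eqref{smooth}, and from the fact that $S\mapsto\min(S,I)$ is a contraction for $\|\cdot\|$.

The multiplier $\sum c_is_i^k$ equals $2$ for $k=0$, vanishes for $1\le k\le N$, and is $O(2^{-k})$. Hence the first two terms in (4) have expectation at most $CN4^{-N}n$. Since $B_0\ge D^2\Psi$, the third term does not exceed the first.
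\end{proof}

Symmetrizing $\nu$ does not change $\Sigma$, so we assume that $\nu$ is even. Set
$$
\Lambda=\log^3n,\qquad \beta=(\Lambda-\Lambda^{-1})^{-1},\qquad M=\lceil ne^{-\ell^{10}}\rceil,\qquad m=\lceil Me^{-\ell^6}\rceil .
$$
Let $y$ have law $\nu$, let $a$ be independent of $y$ with density $\beta a^{-2}$ on $[\Lambda^{-1},\Lambda]$, and put $\theta=ay$. Then
$$
|\theta|\le2\Lambda,\qquad \E\,\theta\otimes\theta\le I/n,\qquad \E a=6\beta\ell .
$$
Let $\theta_1=\theta,\theta_2,\dots,\theta_m$ be independent copies, also independent of $g$, and put
$$
Y=g+\theta_1+\dots+\theta_m .
$$
We denote mutual information by $\mathcal I$.

\begin{lemma}\label{info}
One has $\mathcal I((a,y);Y)\le C\beta\ell^7$.
\end{lemma}
\begin{proof}
Let $X=\sum\theta_i$. Its norm $\|X\|_{A^\circ}$ has mean at most $6\beta\ell m$. For $0<u\le1$ let $(X',g')$ be a conditionally independent copy of $(X,g)$ given $uX+g$. The I-MMSE formula \cite{GSV} states that
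$$\mathcal I(X;Y)=\tfrac12\int_0^1u\,\E|X-X'|^2du .$$
We have $u^2|X-X'|^2=u\langle X-X',g'-g\rangle$. Replace here $g$ and $g'$ by their nearest points in $\ell^6A$ and use Proposition \ref{dist} for the error. This gives
$$
u^2\E|X-X'|^2\le Cu\beta\ell^7m+4ne^{-\ell^{12}/512}.
$$
We apply this bound for $u\ge\Lambda^{-1}$, and $\E|X-X'|^2\le2m$ for smaller $u$. Thus $\mathcal I(X;Y)\le C\beta\ell^7m$. By independence of the summands, $m\,\mathcal I((a,y);Y)\le\mathcal I(X;Y)$.
\end{proof}

Next we smooth by a background that is much denser than $\sum\theta_i$. Let $\mu$ be the image under $(a,y)\mapsto ay$ of the measure $\beta Ma^{-2}da\otimes\nu$, where $(4\Lambda)^{-1}\le a\le\Lambda$. Note that $\mu\ge M\Law(s\theta)$ for $\frac14\le s\le\frac12$. Let $\xi$ be the sum of the points of a Poisson process with intensity $\mu$. Then $\E|\xi|^2\le2M$. Fix a smooth probability density $\chi$ supported in $(\frac14,\frac12)$ and define
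\begin{equation}\label{average}
\begin{aligned}
T^*(z)&=\int s\chi(s)\,\E D^3\Psi\bigl(sz+\sqrt{1-s^2}\,g+\xi\bigr)\,ds,\\
B^*(z)&=4\int_{1/4}^{1/2}\E B\bigl(sz+\sqrt{1-s^2}\,g+\xi\bigr)\,ds .
\end{aligned}
\end{equation}
Finally, set
$$\zeta=T^*(g+\theta)(\theta,\theta),\qquad b=\langle B^*(g+\theta)\theta,\theta\rangle .$$
Both are bounded by $C\Lambda^2$.

\begin{lemma}\label{repr}
One has $\E b+\E|\zeta|^2\le C\beta\ell^{20}$ and
$$\E\bigl|y+\beta^{-1}\E[\zeta\mid y]\bigr|\le C\ell^{10}\Lambda^{-1/2}.$$
\end{lemma}
\begin{proof}
For fixed $y$ put
$$\varphi(u)=\E D^2\Psi(uy+g+\xi)y,\qquad q(u)=\E\langle B(uy+g+\xi)y,y\rangle .$$
By Lemma \ref{linear}, $|\varphi|^2\le Cq$ and $\int q\le C\ell^{20}$. Hence $\E[b\mid y]=4\beta\iint q(sa)\,da\,ds\le C\beta\ell^{20}$.

For fixed $\theta$ let $f_s(z)=\E D^2\Psi(z+s\theta+\xi)\theta$. Then
$$
\zeta=\int s\chi\,O_s(\partial_sf_s)(g)\,ds=-\int\bigl[(s\chi)'O_s+s\chi\,(\partial_sO_s)\bigr]f_s(g)\,ds .
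$$
The operator $\partial_sO_s$ has multipliers $ks^{k-1}\le1$, and $\E|f_s(g)|^2\le Ca^2q(sa)$. So $\E|\zeta|^2\le C\,\E b$.

For the last claim we compute
$$
\beta^{-1}\E[\zeta\mid y]=\int\chi(s)\int_{1/\Lambda}^{\Lambda} s\varphi'(sa)\,da\,ds=\int\chi(s)\bigl[\varphi(s\Lambda)-\varphi(s/\Lambda)\bigr]ds .
$$
The first term contributes at most $C(\ell^{20}/\Lambda)^{1/2}$, and $|\varphi(s/\Lambda)-\varphi(0)|\le C/\Lambda$. By Lemma \ref{linear}, $\|\E D^2\Psi(g+\xi)-I\|^2\le CM$. Since $\Sigma\le I/n$, this gives $\E|\varphi(0)-y|^2\le CM/n$.
\end{proof}

\section{Splitting the third derivatives into independent blocks}

A number is called {\it negligible} if it is at most $Ce^{-c\ell^2}$. It stays negligible after multiplication by a fixed power of $\Lambda$. For random variables we write $X\approx X'$ if $|X-X'|$ is negligible outside an event of negligible probability. The one-sided relation $\lessapprox$ is defined in the same way.

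\begin{proposition}\label{blocks}
There exist
\begin{itemize}
\item an orthogonal projection $P$ for which $\E|y-Py|$ is negligible;
\item a probability space $(\Omega,\pi)$ and pairs $\tau_\omega\prec CB_\omega$, $\omega\in\Omega$, with $\operatorname{rank}B_\omega\le e^{2\ell^5}$;
\item independent $\omega_1,\dots,\omega_m$ with law $\pi$, which given $Y$ are jointly independent of $(a,y)$,
\end{itemize}
such that the vectors $z_j=\tau_{\omega_j}(\theta,\theta)$ satisfy
\begin{gather}
\Bigl\langle p(y),\sum_jz_j\Bigr\rangle\approx\langle p(y),P\zeta\rangle\quad\text{for every map } p:\R^n\to\BB,\label{b1}\\
\sum_j\langle B_{\omega_j}\theta,\theta\rangle\lessapprox b,\qquad
\Bigl|\sum_jz_j\Bigr|\approx\Bigl(\sum_j|z_j|^2\Bigr)^{1/2}\lessapprox2|\zeta| .\label{b2}
\end{gather}
\end{proposition}

\begin{proof}
{\bf Step 1. Additivity.} Let $\xi_s$ be defined like $\xi$, but with intensity $\mu-(m-1)\Law(s\theta)$. Define $\bar T,\bar B$ by \eqref{average} with $\xi_s$ in place of $\xi$. Then $\bar T\prec C\bar B$. We combine them into the symmetric bilinear map
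$$
\A(z)(u,v)=\bigl(\bar T(z)(u,v),\ \langle(I-\bar B(z))u,v\rangle\bigr)\in\R^n\oplus\R .
$$
For fixed $g$ consider the Hoeffding decomposition in $\theta_1,\dots,\theta_m$,
\begin{equation}\label{hoef}
\A(Y)=\A_0(g)+\sum_i\A_1(g,\theta_i)+\mathsf E .
\end{equation}
Here $\A_0$ is the mean, $\A_1$ is centered in its second variable, and $\mathsf E$ collects the terms of order at least two.

Let $f$ be a Hilbert-valued symmetric function of $m+J$ i.i.d. variables. Averaging out $J$ of them multiplies the squared norm of its component of order $k$ by
$$\binom mk\Big/\binom{m+J}k\le\Bigl(\frac m{m+J}\Bigr)^k .$$
Moreover, its kernel of order one has squared norm at most $\Var f/(m+J)$.

Now $\xi_s$ is the sum of $J$ copies of $s\theta$ and an independent remainder, where $J$ is Poisson with mean $M-m+1$. So $\E(J+1)^{-1}\le2/M$. Fix $g$, $s$, $J$ and the remainder, and let $f$ be the Gaussian average of $(D^3\Psi,I-B)$ in \eqref{average}, as a function of the $m+J$ points. By Lemma \ref{linear} and the Efron--Stein inequality, $\Var f\le C(m+J)$. The functions $f(v,\cdot)$ and $\partial_vf$ are bounded by $C|v|$, where $\partial_v$ acts on $g$. Averaging over $s$, $J$ and the remainder, we get for every $g$ and $v$
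\begin{equation}\label{h1}
\E\|\mathsf E\|^2\le\frac{Cm^2}M,\qquad
\E_\sigma\|\A_1(g,\sigma)(v,\cdot)\|^2+\E_\sigma\|\partial_v\A_1(g,\sigma)\|^2\le\frac{C|v|^2}M .
\end{equation}
Here and below $\sigma$ is a copy of $\theta$. Pointwise, $\|\A_0(v,\cdot)\|$, $\|\A_1(v,\cdot)\|$ and $\|\partial_v\A_0\|$ are at most $C|v|$.

As functions of $g$, both $\A_0$ and $\A_1$ are averages of functions $O_sf_s$ with $s\le\frac12$. By Lemma \ref{linear}, $\E\|f_s(g)\|^2\le CM$ in the first case and $\|f_s\|\le C\Lambda$ in the second. So their parts of Hermite degree at least $k\ge0$ satisfy
\begin{equation}\label{h2}
\E_g\|\A_0^{\ge k}\|^2\le C4^{-k}M,\qquad \E_g\|\A_1^{\ge k}(g,\sigma)\|^2\le C4^{-k}\Lambda^2 .
\end{equation}

We also have
\begin{equation}\label{h3}
\A(Y)(\theta,\theta)\approx(\zeta,\ |\theta|^2-b).
\end{equation}
Indeed, given $(g,\theta)$, the left side has variance at most $C\Lambda^4m/M$, by the same averaging principle applied to $\theta_2,\dots,\theta_m$. Its conditional mean is the right side with $\xi$ replaced by $\xi_s+s\sum_{i\ge2}\theta_i$. This vector would have exactly the law of $\xi$ if the number $m-1$ of added terms were Poisson with mean $m-1$. A unit shift changes the law of $J$ by at most $C/\sqrt M$ in total variation. So the two laws differ by at most $C\sqrt{m/M}$.

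\medskip
{\bf Step 2. The blocks.} The form $v\mapsto\E_g\|\A_0(v,\cdot)\|^2$ has trace at most $CM$. Let $F$ be the span of its eigenvectors with eigenvalues at most $e^{-\ell^{10}/2}$, and let $P$ be the projection onto $F$. Then $\operatorname{codim}F\le Cne^{-\ell^{10}/2}$. Hence $\E|y-Py|$ and $\E|\theta-P\theta|$ are negligible.

Put $\kappa=e^{-\ell^5}$. Consider on $F$ the form $v\mapsto\E_g\|\A_1(g,\sigma)(v,\cdot)\|^2$. Let $\Pi_\sigma$ be the projection onto the span of its eigenvectors with eigenvalues above $\kappa$. It does not depend on $g$. By \eqref{h1} and \eqref{h2}
\begin{equation}\label{rank}
\operatorname{rank}\Pi_\sigma\le d:=\frac{C\Lambda^2}\kappa,\qquad \E\Pi_\sigma\le\rho I,\quad \rho:=\frac C{\kappa M},\qquad m\rho\,d^4\le e^{-\ell^6/2}.
\end{equation}
For $\omega=(g,\sigma)$ define
$$\mathsf u_\omega=(\A_0(g)+\A_1(g,\sigma))(\Pi_\sigma\cdot,\Pi_\sigma\cdot).$$
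Let $\mathsf a_\omega$ be obtained from $\mathsf u_\omega$ by applying $\Pi_\sigma$ to its $\R^n$-component. Since $\A_0+\A_1$ is a conditional expectation of $\A(Y)$, we have
$$\mathsf a_\omega=(\tau_\omega,\ \Pi_\sigma-B_\omega),\qquad \tau_\omega\prec CB_\omega,\qquad 0\le B_\omega\le\Pi_\sigma .$$
Also $\|\mathsf u_\omega\|^2\le Cd$. We take $\pi=\gamma\otimes\Law(\theta)$.

We shall often use the following bound. If the pairs $(\sigma_j,\mathsf b_j)$ are i.i.d. and the bilinear maps $\mathsf b_j$ satisfy $\mathsf b_j=\mathsf b_j(\Pi_{\sigma_j}\cdot,\cdot)$, then
\begin{equation}\label{orth}
\E\Bigl\|\sum_{j\le m}\mathsf b_j\Bigr\|^2\le2m\,\E\|\mathsf b_1\|^2 .
\end{equation}
Indeed, $\mathsf c=\E\mathsf b_1$ satisfies $\|\mathsf c\|^2=\E\langle\mathsf c(\Pi_{\sigma_1}\cdot,\cdot),\mathsf b_1\rangle\le\|\mathsf c\|(\rho\,\E\|\mathsf b_1\|^2)^{1/2}$, and $m\rho\le1$.

\medskip
{\bf Step 3. Two ways to discard errors.} Let $(g',\theta_1',\dots,\theta_m')$ be a conditionally independent copy of $(g,\theta_1,\dots,\theta_m)$ given $Y$. It has the same law and the same sum $Y$, so it gives a second decomposition \eqref{hoef} of $\A(Y)$.

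Call a random bilinear map $\mathsf F$ with values in a Euclidean space {\it small} if it is conditionally independent of $(\theta_i)$ given $Y$ and $\E\|\mathsf F\|^2/m$ is negligible.

(I) {\it If $\mathsf F$ is small, then $\mathsf F(P\theta,P\theta)\approx0$.} Indeed, by exchangeability and the Cauchy inequality,
\begin{align*}
\E|\mathsf F(P\theta,P\theta)|&=\frac1m\E\sum_i|\mathsf F(P\theta_i,P\theta_i)|\\
&\le\frac1m\E\Bigl[\|\mathsf F\|\Bigl(\sum_{i,k}\langle P\theta_i,P\theta_k\rangle^2\Bigr)^{1/2}\Bigr]\le C\Lambda^2\Bigl(\frac{\E\|\mathsf F\|^2}m\Bigr)^{1/2}.
\end{align*}

(II) {\it Let $r=e^{\ell^2}$ and let $X$ be a function of $(a,y)$ and $(g',\theta')$. Suppose that for every fixed $(a,y)$ the $L^r$-norm of $X$ under the unconditional law of $(g',\theta')$ is negligible. Then $X\approx0$.} Indeed, under the product of the two marginal laws, $|X|$ exceeds $e$ times this norm with probability at most $e^{-r}$. By the entropy inequality and Lemma \ref{info}, the true probability is at most $(\mathcal I((a,y);Y)+\log2)/r\le2/r$.

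\medskip
{\bf Step 4. Resampling.} Write $\Pi_j',\mathsf u_j',\mathsf a_j'$ for the objects attached to $(g',\theta_j')$. Let $u_j'$ be the $\R^n$-component of $\mathsf u_j'(\theta,\theta)$ and $z_j'=\Pi_j'u_j'$. We claim that
\begin{equation}\label{resample}
\sum_j\mathsf u_j'(\theta,\theta)\approx(\zeta,\ |\theta|^2-b),\qquad \Bigl\langle p(y),\sum_j(Pu_j'-z_j')\Bigr\rangle\approx0 .
\end{equation}
In \eqref{h3} we may replace $\theta$ by $P\theta$ on the left. We expand $\A(Y)$ by \eqref{hoef} in the primed variables and discard the errors one by one.

The term $\mathsf E$ is small by \eqref{h1}. The sum $\sum_j\A_0(g')(\Pi_j'\cdot,\Pi_j'\cdot)$ is small by \eqref{orth}, applied conditionally on $g'$, because each summand has mean square norm at most $de^{-\ell^{10}/2}$. This remains true if $P-\Pi_j'$ is applied to the values of the $j$-th summand.

Split $\A_0(g')$ at Hermite degree $\ell^7$. The high part is small by \eqref{h2}. Fix $v\in F$ with $|v|\le2\Lambda$. By Gaussian hypercontractivity the low part, evaluated at $(v,v)$, has $L^r$-norm at most $4\Lambda^2r^{\ell^7/2}e^{-\ell^{10}/4}$. So (II) applies.

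What is left in the two relations \eqref{resample} are sums $\sum_j\mathsf r(g',\theta_j')$, where respectively
$$
\mathsf r=\A_1-\A_1(\Pi_\sigma\cdot,\Pi_\sigma\cdot)\qquad\text{and}\qquad \mathsf r=(P-\Pi_\sigma)\A_1(\Pi_\sigma\cdot,\Pi_\sigma\cdot).
$$
In the second case only the $\R^n$-component is kept. For $v$ as above and $p\in\BB$, let $X(g,\sigma)$ be $\mathsf r(v,v)$ in the first case and $\langle p,\mathsf r(v,v)\rangle$ in the second. In the first case $X=\A_1(v-\Pi_\sigma v,v+\Pi_\sigma v)$. In the second, $X$ is the value of a symmetric $3$-tensor at $((P-\Pi_\sigma)p,\Pi_\sigma v,\Pi_\sigma v)$. So the definition of $\Pi_\sigma$ gives the first of the bounds
$$
\E_g|X|^2\le4\kappa|v|^4,\qquad |\E_\sigma X|\le C\rho|v|^2,\qquad \E_\sigma|X|^2\le C\rho|v|^4 .
$$
The other two follow from $\E_\sigma\A_1=0$, \eqref{h1}, \eqref{rank} and $|\A_1(\Pi_\sigma v,\Pi_\sigma v)|\le C|\Pi_\sigma v|^2$.

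By the second bound, we may center $\mathsf r$ in $\sigma$ at a negligible cost. Split the centered sum at Hermite degree $\ell^2$. The high part is small by \eqref{h2}. For the low part we use hypercontractivity in $g'$, and then Bernstein's inequality \cite{Pin} for the independent centered summands, viewed as vectors in a Hilbert space $L^2(\gamma)$. Its $L^r$-norm is at most
$$
r^{\ell^2/2}\cdot Cr\Lambda^2\bigl(\sqrt\kappa+\sqrt{m\rho}\bigr),
$$
which is negligible. By (I) and (II) we obtain \eqref{resample}.

\medskip
{\bf Step 5. Independence.} The blocks $\mathsf a_j'$ share the vector $g'$. Let $\omega_j=(g_j,\sigma_j)$ be independent with law $\pi$. We show that $\mathsf S'=\sum\mathsf a_j'$ and $\mathsf S=\sum\mathsf a_{\omega_j}$ are close in the quadratic Wasserstein distance.

We use the inequality
\begin{equation}\label{zol}
W_2^2(\mathsf S',\mathsf S)\le2\sup\bigl\{\E f(\mathsf S)-\E f(\mathsf S'):-2I\le D^2f\le2I\bigr\}.
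\end{equation}
It is known (see \cite{BB}), and here is a proof. An optimal coupling is carried by pairs $x'$, $x\in\partial\phi(x')$ with $\phi$ convex. Let $e=\inf_u[\phi(u)+\frac12|\cdot-u|^2]$ and $f(z)=e(2z)-|z|^2$. Then $-2I\le D^2f\le2I$ and $\nabla f(\frac{x+x'}2)=x-x'$. Hence $f(x)-f(x')\ge\frac12|x-x'|^2$.

In \eqref{zol} we may take $f$ smooth. Interpolate between the two laws by replacing $g_j$ with $\sqrt t\,g_0+\sqrt{1-t}\,g_j$, where $g_0$ is one more independent Gaussian vector. Let $D_j$ be the differential of the $j$-th block in its Gaussian variable, and $K_i=\sum_{j\ne i}D_j$. Gaussian integration by parts gives
$$
\frac d{dt}\E f=\frac12\sum_i\E\Tr\bigl(D^2f\cdot D_iK_i^{T}\bigr).
$$
The operator $D_i$ has rank at most $2d^3$, and $\|D_i\|^2\le Cd$ by \eqref{smooth}. By \eqref{h1} and \eqref{rank}, $\E_\sigma\|\partial_v\mathsf a_{(g,\sigma)}\|^2\le C\rho|v|^2$ for every $g$. So \eqref{orth}, applied conditionally on $(g_0,g_i,\sigma_i)$, yields $\E\|D_iK_i^T\|^2\le Cm\rho d$. The nuclear norm of $D_iK_i^T$ is at most $\sqrt{2d^3}\,\|D_iK_i^T\|$. Therefore
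$$W_2^2(\mathsf S',\mathsf S)\le Cm\sqrt{m\rho d^4}.$$

We now generate $(\omega_j)$ from $(g',\theta')$ by the Markov kernel that realizes an optimal coupling. By \eqref{rank} the difference $\mathsf S-\mathsf S'$ is small. By (I), $\mathsf S(\theta,\theta)\approx\mathsf S'(\theta,\theta)$. Together with \eqref{resample} this proves \eqref{b1}.

\medskip
{\bf Step 6. Orthogonality.} Let $R=\sum\Pi_{\sigma_j}$. The scalar component of \eqref{resample} and Step 5 give
$$
\sum_j\langle B_{\omega_j}\theta,\theta\rangle\approx\langle R\theta,\theta\rangle-|\theta|^2+b\le\langle(R-I)_+P\theta,P\theta\rangle+b .
$$
The matrix $R$ has the same nonzero spectrum as the block Gram matrix $(\Pi_{\sigma_i}\Pi_{\sigma_j})_{i,j}$. Hence
$$\E\|(R-I)_+\|^2\le\E\sum_{i\ne j}\Tr\Pi_{\sigma_i}\Pi_{\sigma_j}\le m^2\rho d .$$
So $(R-I)_+$ is small, and the first part of \eqref{b2} follows.

Next consider the bilinear map $\bigl(\Pi_i'\sum_{j\ne i}\mathsf u_j'\bigr)_{i\le m}$ with values in $(\R^n)^m$. By \eqref{rank} and \eqref{orth} its mean square norm is at most $Cm^2\rho d$, so it is small. The same holds with $\mathsf a_j'$ in place of $\mathsf u_j'$. Put $u'=\sum u_j'$, $z'=\sum z_j'$ and $\alpha^2=\sum|z_j'|^2$. By (I), for some $\varepsilon\approx0$,
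$$
\sum_i|\Pi_i'u'-z_i'|^2\le\varepsilon^2,\qquad \sum_i|\Pi_i'z'-z_i'|^2\le\varepsilon^2 .
$$
Pairing with $(z_i')$, we get $|\langle z',u'\rangle-\alpha^2|\le\varepsilon\alpha$ and $\bigl||z'|^2-\alpha^2\bigr|\le\varepsilon\alpha$. Consequently
$$|z'|\approx\alpha\le2|u'|+\varepsilon\approx2|\zeta| .$$
The same argument for the blocks $\mathsf a_{\omega_j}$ gives $(\sum|z_j|^2)^{1/2}\approx|\sum z_j|$. Finally $\sum z_j\approx z'$ by Step 5. This proves \eqref{b2}.
\end{proof}

\section{The structure of the polar body}\label{hull}

We use Talagrand's theorem \cite{Tal} in the following form. For every bounded symmetric $S\subset\R^n$ there are vectors $v_1,v_2,\dots$ with
$$|v_k|\le(2\log(k+1))^{-1/2},\qquad S\subset Cw(S)\,[\{v_k\}].$$
A union of $n$ such sequences, with zero vectors omitted, is admissible.

\begin{proposition}\label{fractional}
If $(A,\nu)$ is balanced, there is an admissible set $Z$ such that
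$$
\int\min\bigl(1,\ \log n\cdot\dist(y,\ell^{23}[Z])\bigr)\,d\nu(y)\le\tfrac14 .
$$
\end{proposition}
\begin{proof}
Let $\mathcal G$ be an event, with negligible complement, on which the errors in \eqref{b2} are negligible. Set
$$v(y)=-\beta^{-1}\E\Bigl[1_{\mathcal G}\sum_jz_j\Bigm|y\Bigr].$$
The vector $1_{\mathcal G}\sum z_j-P\zeta$ is bounded by $C\Lambda^2$. Apply \eqref{b1} with $p(y)$ equal to the direction of its conditional mean. In view of Lemma \ref{repr} we obtain
\begin{equation}\label{approx}
\E|y-v(y)|\le C\ell^{10}\Lambda^{-1/2}.
\end{equation}

Given $(a,y)$, let $h$ and $h_0\le h$ be the densities with respect to $\pi$ of
$$\frac1m\sum_j\mathbb P(\omega_j\in\cdot\mid a,y)\qquad\text{and}\qquad\frac1m\sum_j\mathbb P(\omega_j\in\cdot\,,\ \mathcal G\mid a,y).$$
Since the $\omega_j$ are independent, convexity of entropy and Lemma \ref{info} give
$$
m\,\E\int(h\log h-h+1)\,d\pi\le\sum_j\mathcal I((a,y);\omega_j)\le\mathcal I((a,y);Y)\le C\beta\ell^7 .
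$$
Define the level $\iota(\omega)=\max(2,\lceil\log h(\omega)\rceil)$. Where $\iota\ge3$ we have $\iota h\le4(h\log h-h+1)$. Hence
$$\E\sum_j\iota(\omega_j)1_{\{\iota(\omega_j)\ge3\}}\le C\beta\ell^7 .$$
We combine this with the Cauchy inequality, \eqref{b2} and Lemma \ref{repr}. At level $2$ we use instead $|z_j|\le C\langle B_{\omega_j}\theta,\theta\rangle$. The result is
\begin{equation}\label{weight}
\beta^{-1}\E\,1_{\mathcal G}\sum_j\Bigl(\langle B_{\omega_j}\theta,\theta\rangle+\sqrt{\iota(\omega_j)}\,|z_j|\Bigr)\le C\ell^{20}.
\end{equation}

For every $i\ge2$ draw a new independent sample $\Omega_i$ of $n_i=n\lceil e^i\rceil$ points with law $\pi$. Set
$$
\hat v(y)=-\frac m\beta\sum_{i\ge2}\frac1{n_i}\sum_{\omega\in\Omega_i}\E_a\bigl[h_0(\omega)1_{\{\iota(\omega)=i\}}\tau_\omega(\theta,\theta)\bigr].
$$
The mean of $\hat v(y)$ over the samples is $v(y)$. Since $h_0\le e^i$ at level $i$,
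$$
\E|\hat v(y)-v(y)|^2\le\frac m{n\beta^2}\,\E\,1_{\mathcal G}\sum_j|z_j|^2 ,
$$
which is negligible.

Introduce the sets
$$
S_{\omega,i}=\{\pm\tau_\omega(u,u):\langle B_\omega u,u\rangle\le1\}\cap i^{-1/2}\BB .
$$
The vector $\tau_\omega(\theta,\theta)$ belongs to $\bigl(\langle B_\omega\theta,\theta\rangle+\sqrt i\,|\tau_\omega(\theta,\theta)|\bigr)S_{\omega,i}$. So $\hat v(y)$ lies in $\Theta$ times the closed convex hull of all the sets $S_{\omega,i}$ with $\omega\in\Omega_i$. Here $\Theta$ is a random number, and $\E\Theta\le C\ell^{20}$ by \eqref{weight}.

By \eqref{nck}, $w(S_{\omega,i})\le C\ell^{5/2}$. The supremum of $\langle g,\cdot\rangle$ over $S_{\omega,i}$ exceeds its mean by $u$ with probability at most $e^{-iu^2/2}$. Arrange the sets into $n$ groups, each containing $\lceil e^i\rceil$ sets of every level $i$. By the union bound, the union of each group has Gaussian width at most $C\ell^{5/2}$. Talagrand's theorem provides an admissible $Z$, depending only on the samples, with $\hat v(y)\in C\ell^{5/2}\Theta\,[Z]$.

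The probability that $C\ell^{5/2}\Theta>\ell^{23}$ is at most $\frac18$. By \eqref{approx}, $\log n\cdot\E|y-\hat v(y)|\le\frac18$. Some realization of the samples therefore has the required property.
\end{proof}

The proposition concerns a single measure $\nu$, and the position depends on that measure. A fixed point argument makes it the worst possible measure for its own position.

\begin{proof}[Proof of Theorem \ref{structure}]
Start with an arbitrary symmetric body $A$. Fix a finite set $X\subset A^\circ$ with $A^\circ\subset2\operatorname{conv}X$. For a matrix $S>0$ and a probability measure $\nu$ on $X$, let $x$ maximize
$$\langle S^{1/2}g,x\rangle-U(x)-\tfrac12\langle Sx,x\rangle ,$$
and set
$$
\mathcal M(S,\nu)=\tfrac12\bigl(\E(D^2U(x)+S)^{-1}\bigr)^{-1}.
$$
The equation $\mathcal M(S,\nu)=S$ says that $S^{1/2}A$ and the image of $\nu$ under $S^{-1/2}$ form a balanced pair.

Comparison with the origin shows that $5\Phi(x)\le5\Phi(0)+|g|^2/2$. So with probability at least $\frac34$ the point $x$ lies in a compact subset of the interior of $A$ that does not depend on $S$ and $\nu$. On this subset $\varepsilon I\le D^2U\le RI$, with $\varepsilon,R>0$ independent of $\nu$. If $\frac\varepsilon4I\le S\le2RI$, then
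$$\frac1{4R}I\le\E(D^2U(x)+S)^{-1}\le\frac2\varepsilon I .$$
Thus the continuous map $\mathcal M$ preserves this compact convex set of matrices.

Next let
$$
V(S,\nu)=\inf_{Z\text{ admissible}}\int\min\bigl(1,\ \log n\cdot\dist(S^{-1/2}y,\ell^{23}[Z])\bigr)\,d\nu(y).
$$
This function is continuous, being an infimum of an equicontinuous family, and it is concave in $\nu$. By Kakutani's theorem there is a pair $(S,\nu)$ such that $\mathcal M(S,\nu)=S$ and $\nu$ maximizes $V(S,\cdot)$. After a linear change of variables $S=I$. Then (a) and (b) hold by Proposition \ref{volume} and Corollary \ref{corb}. By Proposition \ref{fractional}, $V(I,\nu')\le\frac14$ for {\it every} probability measure $\nu'$ on $X$.

By Sudakov's inequality and (b), the set $X$ contains a $(1/\log n)$-net with at most $\exp(C\log^3n)$ points. Taking $\nu'$ uniform on the net, we find an admissible $Z_1$ such that at least half of the net lies within distance $1/\log n$ of $\ell^{23}[Z_1]$. Repeat with the remaining points. After at most $C\log^3n$ steps the net is exhausted. The set $Z=\ell^{-1}\bigcup_kZ_k$ is admissible by \eqref{adm}, and $X\subset\ell^{24}[Z]+\frac2{\log n}\BB$. This gives (c).
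\end{proof}

\section{Applications: operators between convex bodies}

Let $A_1,A_2$ and $Z_1,Z_2$ be as in Theorem \ref{structure}. Let $\Gamma$ be an $n\times n$ matrix with independent standard Gaussian entries.

\begin{lemma}\label{matrix}
One has $\mathbb P\bigl(\Gamma A_1^\circ\subset C\ell^{49}A_2\bigr)\ge\exp(-n^2/\log^3n)$.
\end{lemma}
\begin{proof}
Put $R_i=(A_i^\circ+2\ell^{24}[Z_i])\cap\frac4{\log n}\BB$. By \eqref{adm} and the union bound, $w([Z_i])\le C\sqrt{\log n}$. So $w(R_i)\le C\ell^{24}\sqrt{\log n}$. Chevet's inequality bounds $\E\sup_{r_i\in R_i}\langle\Gamma r_1,r_2\rangle$ by $C\ell^{24}/\sqrt{\log n}$. Hence this supremum is at most $1$ with probability at least $\frac12$.

Consider in addition the events
$$
\Gamma z_1\in\ell A_2,\qquad \Gamma^Tz_2\in\ell A_1,\qquad |\langle\Gamma z_1,z_2\rangle|\le\ell\qquad(z_1\in Z_1,\ z_2\in Z_2).
$$
The negative logarithms of their probabilities are at most
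$$
Ce^{-c\ell^2/|z_1|^2}n\log n,\qquad Ce^{-c\ell^2/|z_2|^2}n\log n,\qquad Ce^{-c\ell^2/|z_1|^2-c\ell^2/|z_2|^2},
$$
by (b) and the Gaussian tail bound. By \eqref{adm}, the sum over all these events is at most $Ce^{-c\ell^2}n^2\log n$. Every event considered so far is convex and symmetric in $\Gamma$. By Royen's Gaussian correlation inequality \cite{Roy}, the probability of their intersection is at least the product of their probabilities, which exceeds $\exp(-n^2/\log^3n)$.

By (c), any $y_i\in A_i^\circ$ equals $x_i+r_i$ with $x_i\in2\ell^{24}[Z_i]$ and $r_i\in R_i$. On the intersection,
$$
\langle\Gamma y_1,y_2\rangle=\langle\Gamma x_1,y_2\rangle+\langle\Gamma y_1,x_2\rangle-\langle\Gamma x_1,x_2\rangle+\langle\Gamma r_1,r_2\rangle\le C\ell^{49}.
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{tensor}]
The inequality is invariant under separate linear maps of $A_1$ and $A_2$, so we may use the positions above. The volume of a set is at least its Gaussian measure. It remains to apply Lemma \ref{matrix} and (a).
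\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After translations we have $|K\cap-K|\ge2^{-n}|K|$ and $L\subset L-L$. By the Rogers--Shephard inequality $|L-L|\le4^n|L|$. Let $A_1$ and $A_2$ be the linear images of $(L-L)^\circ$ and $K\cap-K$ given by Theorem \ref{structure}. Then $\vr(K,L)\le8\vr(A_2,A_1^\circ)$.

Let $s_1\le\dots\le s_n$ be the singular values of $\Gamma$. By a theorem of Szarek \cite{Sz}, $\mathbb P(s_k\le ck/\sqrt n)\le e^{-k^2}$ for a small universal $c$. Comparing with Lemma \ref{matrix}, we find a matrix $\Gamma$ such that
$$\Gamma A_1^\circ\subset C\ell^{49}A_2,\qquad s_k\ge ck/\sqrt n\quad\text{for all } k\ge n/\log n .$$
Let $O$ be the orthogonal factor in its polar decomposition, and $T=\Gamma+O$. By (a), $OA_1^\circ\subset4A_2$, so $TA_1^\circ\subset\ell^{50}A_2$. Moreover,
$$
|\det T|=\prod_k(1+s_k)\ge\prod_{n/\log n\le k\le n}\frac{ck}{\sqrt n}\ge(c'\sqrt n)^n .
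$$
Using (a) once more, we conclude that
$$
\vr(A_2,A_1^\circ)\le\frac{\ell^{50}|A_2|^{1/n}}{|\det T|^{1/n}|A_1^\circ|^{1/n}}\le C\ell^{50}\sqrt n .
$$
\end{proof}

\begin{remark}
The remaining factor comes from the accuracy $1/\log n$ required in {\rm(c)}. To reach it we use blocks whose rank grows with $n$, and a number of summands much smaller than $n$. Each of these costs a power of $\log\log n$. We do not know how to avoid either loss.
\end{remark}

\end{document}
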